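\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bB}{\overline{\mathcal{B}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
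\newcommand{\cT}{\mathcal{T}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Schur}{\mathsf{S}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Tor}{T}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title[Symplectic coefficients in Harer's range]{The cohomology of the mapping
class group with symplectic coefficients in Harer's range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\em Key words and phrases: mapping class group, Torelli group,
symplectic representations, homological stability, Lagrangian Grassmannian.}}

\begin{abstract}
Garoufalidis and Getzler describe the stable cohomology of the mapping class
group with symplectic coefficients by a quadratic algebra. In genus $g$, this
description is known to hold up to degree about $g/4$, and beyond degree $g/3$
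the groups cease to be stable. We prove that, for $g$ large, the genus $g$
version of the algebra computes the cohomology in all degrees up to
$(2/3-\eps)g$, for every partition of size $O(g)$. In the same range we obtain
the multiplicities of these representations in the cohomology of the Torelli
group, and all relations among the classes defined by the Johnson homomorphism.
The proof identifies the homology in genus $g$ with the sections of a vector
bundle on a Lagrangian Grassmannian.
\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}

Let $\Ga_g$ be the mapping class group of a closed oriented surface $\Sigma_g$
of genus $g\ge3$. Its action on $\HH=\HH_g=H_1(\Sigma_g,\C)$ gives an exact
sequence
$$
1\longrightarrow \Tor_g\longrightarrow\Ga_g\longrightarrow\Sp(2g,\Z)
\longrightarrow1,
$$
where $\Tor_g$ is the Torelli group. Thus the irreducible symplectic
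representation $\<\mu\>$ attached to a partition $\mu$ with at most $g$ parts is
a $\Ga_g$-module. The cohomology groups of these modules form one algebra
$$
\cH^\bullet(\Ga_g)=H^\bullet(\Ga_g,\cO(\Sp))
=\bigoplus_\mu H^\bullet(\Ga_g,\<\mu\>)\ot\<\mu\>.
$$
By Johnson's work its degree one part is $\<1^3\>$, and by Hain \cite{Hain} its
quadratic relations are $\<2^2\>$. Hence there is a map of algebras
$$
\varphi:\sA_g=\Lambda^\bullet(\<1^3\>)/(\<2^2\>)\longrightarrow
\cH^\bullet(\Ga_g).
$$
Garoufalidis and Getzler \cite{GG} compute the character of $\sA_g$ as
$g\to\infty$ and identify the limit with the stable cohomology. This paper is
about the corresponding problems in a given genus:
\begin{itemize}
\item[(P1)] compute $H^k(\Ga_g,\<\mu\>)$ for $k$ up to $2g/3$, which is Harer's
range for trivial coefficients, allowing $\mu$ to grow with $g$;
\item[(P2)] in the same range, find the kernel of the map
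$\Lambda^k(\<1^3\>)\to H^k(\Tor_g,\C)$ induced by the Johnson homomorphism.
\end{itemize}
Large partitions cannot be avoided in (P2), because $\sA_g^k$ involves
partitions of size up to $3k$.

\subsection{Stability with symplectic coefficients}

For fixed $k$ and $\mu$, the groups $H^k(\Ga_g,\<\mu\>)$ stabilize. The limit is
known from the work of Harer, Looijenga, Kawazumi, Morita, Madsen and Weiss
\cite{Ha,Loo,Kaw,KM,MW}; see \cite{GG,KRW} for its description by graphs.
Boldsen's stable range \cite{Bol} has the form $2g\ge3k+2|\mu|+c$. When
$|\mu|=3k$ it reaches degree about $2g/9$. Miller, Patzt, Petersen and
Randal-Williams \cite{MPPRW} proved stability up to degree about $g/4$ for all
$\mu$ at once.

A stability theorem cannot solve (P1): there are unstable groups as soon as
$3k\ge g+2$ (see Section \ref{sec.compute}). We show that the algebra $\sA_g$,
formed in genus $g$, accounts exactly for this instability.

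Problem (P2) was solved for $k=2$ by Hain \cite{Hain}, and for $g\gg k$ by Kupers
and Randal-Williams \cite{KRW}. Gaifullin \cite{Gai} has recently proved that
$H_k(\Tor_g,\mathbb Q)$ is a finite-dimensional algebraic representation for
$k\le g-2$, and we use his theorem.

\subsection{Statement of the results}

\begin{theorem}
\label{thm.main}
For every $r\ge1$ there is a constant $c_r$ with the following property. If $\mu$
has at most $m$ parts larger than $r$, and
$$
2g\ \ge\ 3k+6m+c_r,
$$
then $\varphi$ induces an isomorphism
$(\sA_g^k\ot\<\mu\>)^{\Sp}\cong H^k(\Ga_g,\<\mu\>)$.
\end{theorem}

The inequality involves neither the size nor the length of $\mu$. Since one can
take $m\le|\mu|/r$, choosing $r\ge3C/\eps$ gives the following.

\begin{corollary}
\label{cor.main}
Let $\eps>0$ and $C\ge3$, and let $g$ be sufficiently large in terms of them. For
all $k\le(\frac23-\eps)g$ and all $\mu$ with $|\mu|\le Cg$,
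$$
H^k(\Ga_g,\<\mu\>)\cong(\sA_g^k\ot\<\mu\>)^{\Sp}.
$$
In particular $\varphi$ is injective in these degrees.
\end{corollary}

In these degrees we may therefore regard the Mumford--Morita--Miller classes
$\kappa_i$ as invariant elements of $\sA_g$.

\begin{theorem}
\label{thm.torelli}
Under the hypotheses of Corollary \ref{cor.main}:
\begin{enumerate}
\item the kernel of $\Lambda^k(\<1^3\>)\to H^k(\Tor_g,\C)$ is the degree $k$ part
of the ideal generated by $\<2^2\>$ and $\kappa_1,\kappa_3,\kappa_5,\dots$;
\item $\<\mu\>$ has the same multiplicity in $H^k(\Tor_g,\C)$ as in the $k$th
cohomology of the Koszul complex $\sA_g\ot\Lambda[y_1,y_3,\dots]$, where
$dy_i=\kappa_i$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm.main} also holds for surfaces with one marked point or one
boundary component. Section \ref{sec.compute} gives an explicit character formula
in the latter case.

\begin{remark}
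The constants $c_r$ are not computed here. Also, Theorem \ref{thm.main} does not
cover partitions which contain a rectangle with a positive proportion of the $g$
rows and an unbounded number of columns. These do not occur in $\sA_g^k$ for
$k\le g$. One expects their cohomology to vanish in our range, but we do not
prove this.
\end{remark}

\subsection{The method}

Take coefficients in $\Lambda(\HH\ot\C^r)$. By Howe duality, Harer's
stabilization map then becomes one Pl\"ucker coordinate on the Lagrangian
Grassmannian $X$ of $\C^{2r}$. Inverting that coordinate gives the stable
homology. Using all the coordinates gives a sheaf on $X$. We show that the
homology in genus $g$ is computed by the cohomology of the $g$th twist of this
sheaf (Section \ref{sec.stability}), and that the higher sheaf cohomology
vanishes (Section \ref{sec.vanishing}).

The first step uses the $E_2$-cells of Galatius, Kupers and Randal-Williams
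\cite{GKRW}, as does \cite{MPPRW}. It treats the long rows of $\mu$ with the
complex of homologous curves, whose acyclicity is due to Minahan \cite{Min} and
which is also the main tool in \cite{Gai}. That relations in finite genus come
from symplectic invariant theory is an idea of Morita, and the link between
modification rules and Bott's theorem appears in \cite{SSW}.

\section{Stable cohomology and the Lagrangian Grassmannian}
\label{sec.stable}

Let $\Ga_{g,s}$ be the mapping class group of a surface $\Sigma_{g,s}$ with $s$
boundary components. A superscript denotes ordered marked points, and $\natural$
denotes boundary connected sum. We work with $\Ga_{g,1}$ until Section
\ref{sub.closed}. From now on $r$ is fixed, and $c$ denotes various constants
which depend only on $r$.

\subsection{Twisted Mumford--Morita--Miller classes}
\label{sub.mmm}

For $a,b\ge0$ with $a+b\ge2$, Kawazumi defined a class
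$$
m_{a,b}\in H^{2a+b-2}(\Ga_{g,1},\Lambda^b\HH),
$$
which we picture as a vertex of genus $a$ with $b$ legs. The class $m_{0,2}$ is
the symplectic form $\omega$, and $m_{a,0}=\pm\kappa_{a-1}$. We need three facts
\cite{Kaw,KM,MW}; see also \cite{KRW}.
\begin{itemize}
\item[(a)] For $g\gg k,n$, the products of such vertices, with their legs
labelled bijectively by $\{1,\dots,n\}$, give a basis of
$H^k(\Ga_{g,1},\HH^{\ot n})$.
\item[(b)] The $m_{a,b}$ are additive under $\natural$.
\item[(c)] For classes of positive degree, contracting a leg of $m_{a,b}$ with a
leg of $m_{a',b'}$ gives $\pm m_{a+a',b+b'-2}$. Contracting two legs of
$m_{a,b}$ gives $\pm m_{a+1,b-2}$.
\end{itemize}

\subsection{Howe duality}

Let $W=\C^r$ and $F_g=\Lambda(\HH_g\ot W)$. The group $G=\Sp(W\oplus W^*)$ acts on
$F_g$, commuting with $\Sp(\HH_g)$ and compatibly with $F_{g+h}=F_g\ot F_h$
\cite{Howe}. Its Lie algebra is generated by multiplication by
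$\omega\ot\Sym^2W$ and by the adjoint contractions. The coinvariants
$S_g=(F_g)_{\Sp}$ are irreducible under $G$, and $S=\bigoplus_gS_g$ is the
homogeneous coordinate ring of the Lagrangian Grassmannian $X$ of $G$.

Let $\sigma\in S_1$ be the class of $1\in F_1$. The chart $\{\sigma\ne0\}$ is an
affine space with coordinate ring $\Sym(\Sym^2W)$. The stabilizer of its origin
$o$ is a parabolic subgroup with Levi factor $\GL(W)$. The tautological bundle
$\cS$ has fibre $W$ at $o$, and $\det\cS=\cO(-1)$.

\subsection{The homology bundles}
\label{sub.bundles}

Let $U=\C^m$ and $E_g=F_g\ot\Sym(\HH_g\ot U)$. If $\mu$ has at most $m$ parts
larger than $r$, then $\<\mu\>$ is a summand of $E_g$. Put
$$
B_k=\bigoplus_gH_k(\Ga_{g,1},E_g).
$$
The operation $\natural$ makes $\bigoplus_kB_k$ a supercommutative $S$-algebra
with an action of $G$. Here the parity is $k$ plus the degree in $W$. Let
$\cB=\bigoplus_k\cB_k$ be the associated sheaf of algebras on $X$.

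Multiplication by $\sigma$ is the usual stabilization. So the sections of $\cB$
over $\{\sigma\ne0\}$ are the stable homology. By (a) and (b), this is the free
supercommutative algebra on the spaces
\begin{equation}
\label{eq.gens}
\bigoplus_{i+j=b}\Sym^iW\ot\Lambda^jU\quad\text{in degree }2a+b-2,
\qquad a+b\ge2,
\end{equation}
dual to the $m_{a,b}$ with legs labelled by $W^*$ and $U^*$. The summand
$\Sym^2W$ in degree $0$ gives the coordinates of the chart. By equivariance, each
$U$-degree of $\cB_k$ is a homogeneous vector bundle of finite rank. The fibre of
$\cB$ at $o$ is free on the remaining generators.

\section{Graph calculus and a vanishing theorem}
\label{sec.vanishing}

\begin{proposition}
\label{prop.vanishing}
If $2g\ge3k+2m+c$, then $H^p(X,\cB_k(g))=0$ for all $p>0$.
\end{proposition}

The irreducible factors of $\cB_k$ do have higher cohomology for $g$ up to about
$3k$. The point is that the extensions between them, which are given by the
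contraction formula (c), cancel it.

Let $\bB$ be the quotient of $\cB$ by the ideal generated by the part of $\cB_0$
of positive $U$-degree. Its fibre is free on the generators \eqref{eq.gens} of
positive degree. Let $\cG_k$ be its bundle of indecomposables in degree $k$.

\begin{lemma}
\label{lem.nef}
The bundles $\bB_2(3)$ and $\cG_3(4)$ are nef.
\end{lemma}

\begin{proof}
A homogeneous bundle on $X$ is nef if its restriction to a line is nef. Indeed,
every curve in its projectivization is rationally equivalent to an effective
cycle stable under a Borel subgroup \cite{Hir}, and the only stable curve in $X$
is the Schubert line.

Choose a basis of $W^*$ and one of its elements $w$. The orbit of $o$ under the
corresponding $\SL_2\subset G$ is a line. The unipotent element fixing $o$ is the
exponential of an operator which acts on the dual of the fibre as the sum
$\Delta$ of all contractions of two legs labelled $w$. Consider a Jordan block of
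$\Delta$ whose terms have $j,j-2,\dots,j'$ legs labelled $w$. It is an
irreducible representation of $\SL_2$ tensored with a character, so on the line
it gives a sum of copies of $\cO(-(j+j')/2)$. Hence the twist by $\cO(n)$ is nef
provided that, for every $j>n$, the map $\Delta^{j-n}$ is injective on the part
with $j$ legs labelled $w$.

Write $[\cdots]_a$ for a vertex of genus $a$ with the indicated labels, omitting
$a=0$. Let $u,u'$ denote labels other than $w$, taken from $W^*$ or $U^*$. For
$\cG_3$ and $n=4$ the only case is $j=5$, and
$\Delta[wwwww]=\pm10[www]_1\ne0$. For $\bB_2$ and $n=3$ there are three cases.

If $j=6$, the only monomial is $[www]^2$. Its $15$ complete contractions are $6$
theta graphs and $9$ dumbbells. Graphs of the same type contribute equally, so
$\Delta^3[www]^2$ is a nonzero multiple of $(\pm6\pm9)m_{2,0}\ne0$.

If $j=5$, the monomials are $[www][wwu]$. The decomposable part of the image of
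such a monomial under $\Delta^2$ is a nonzero multiple of $[w]_1[u]_1$.

If $j=4$, we have $\Delta[wwww]=\pm6[ww]_1$. The other monomials are
$$
[www][w]_1,\qquad [www][wuu'],\qquad [wwu][wwu'].
$$
The decomposable parts of their images are nonzero multiples of
$$
[w]_1^2,\qquad [w]_1[wuu'],\qquad [u]_1[wwu']+[wwu][u']_1,
$$
and these are linearly independent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.vanishing}]
The bundles in Lemma \ref{lem.nef} are polynomial functors of $U$ of degree at
most $6$. They are therefore sums of copies of finitely many nef bundles which do
not depend on $m$. Let $\cE$ be the direct sum of these and of the globally
generated bundles $(\Lambda^i\cS)(1)$, $0\le i\le r$.

Demailly's theorem \cite[Theorem 7.3.14]{Laz} says that for $\cE$ nef,
$\mathcal L$ ample and $\lambda$ of length $h$, the bundle
$K_X\ot\Schur^\lambda\cE\ot(\det\cE)^h\ot\mathcal L$ has no higher cohomology.
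Since $\operatorname{Pic}X=\Z$, it follows that
\begin{equation}
\label{eq.dem}
H^p(X,\cE^{\ot n}(t))=0\qquad\text{for all }p>0,\ n\ge0,\ t\ge c.
\end{equation}
Say that a bundle has \emph{level} $\le\ell$ if it has a filtration whose
quotients are summands of bundles $\cE^{\ot n}(-t)$ with $t\le\ell$. Levels add
under tensor products, and multiply by $|\lambda|$ under $\Schur^\lambda$. By
\eqref{eq.dem}, if $\cF$ has level $\le\ell$ then $\cF(g)$ has no higher
cohomology for $g\ge\ell+c$.

The bundle $\Schur^\lambda\cS$ is a summand of a product of $\lambda_1$ exterior
powers of $\cS$. So a homogeneous bundle has level $\le\ell$ if all constituents
$\Schur^\lambda W$ of its fibre have $\lambda_1\le\ell$. This has two
consequences. First, $\cB_0$ has fibre $\Lambda(W\ot U)\ot\Sym(\Lambda^2U)$, so it
has level $\le m$. Second, $\cG_k$ has level $\le k+2$. With Lemma \ref{lem.nef}
for $k=3$, we see that $\cG_k$ has level $\le3k/2$ for every $k\ge3$.

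Let $\cC\subset\bB$ be the subalgebra generated in degrees $1$ and $2$. Since the
fibre of $\cB$ is a free algebra, $\cB$ has an equivariant filtration with
associated graded
$$
\cB_0\ot\Sym\Bigl(\bigoplus_{k\ge3}\cG_k\Bigr)\ot\cC .
$$
Here symmetric powers are taken in the super sense.

Replace $\cC$ by its Koszul resolution $\Sym(\bB_2)\ot\Lambda(\bB_2)\ot\cC$ as a
module over $\Sym(\bB_2)$, and filter by the degree in the first factor. This
builds $\cC$ from the complexes $\Sym^n(\bB_2)\ot\cT_i[i]$, where
$\cT_i=\operatorname{Tor}_i^{\Sym(\bB_2)}(\cC,\cO)$.

Let $V_k$ be the fibre of $\cG_k$. The fibres of $\cC$ and $\bB_2$ are
$\Sym(V_1\oplus V_2)$ and $\Sym^2V_1\oplus V_2$. Hence the fibre of $\cT_i$ is
$$
\operatorname{Tor}_i^{\Sym(\Sym^2V_1)}(\Sym V_1,\C)
=\bigoplus_\lambda\Schur^\lambda V_1 .
$$
By \cite{JPW}, the sum is over the self-conjugate $\lambda$ with
$|\lambda|=2i+\rho$, where $\rho$ is the length of the diagonal of $\lambda$.
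This is an identity of polynomial functors, so it holds for super vector spaces.
From $\rho^2\le|\lambda|$ we get $|\lambda|\le3i+1$. As $V_1$ has degree at most
$3$ in $W$, the bundle $\cT_i$ has level $\le9i+3$.

A term containing $\cT_i[i]$ contributes to $H^p$ through the $H^{p+i}$ of a
vector bundle. For $p>0$, only the terms with $i<\dim X$ matter. Since $\bB_2$
has level $\le3$, all such terms of degree $k$ have level
$\le m+3k/2+9\dim X$. The proposition follows.
\end{proof}

\section{Homological stability over the Pl\"ucker ring}
\label{sec.stability}

\subsection{The defect of a module}

The surfaces $\Sigma_{g,1}$ form a braided monoidal groupoid under $\natural$, and
$g\mapsto F_g$ is a braided monoidal functor to super vector spaces. Therefore
$$
L=\bigoplus_gC_\bullet(\Ga_{g,1},F_g)
$$
is an $E_2$-algebra with $H_0(L)=S$. For a polynomial functor $V$, we have the
$L$-module
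$$
L(V)=\bigoplus_gC_\bullet(\Ga_{g,1},F_g\ot V(\HH_g)).
$$
We write $H_{g,d}$ for homology in genus $g$ and degree $d$. All constructions
with modules are derived. Since $L$ is an $E_2$-algebra, a homology class $z$ of
$L$ acts on any module $M$ by a module map, and $M/z$ denotes its cone.

Fix a basis $s_1,\dots,s_N$ of $S_1$, and write $M/S_1$ for the iterated cone
$M/(s_1,\dots,s_N)$. Say that $M$ has \emph{defect} $\le b$ if
$$
H_{g,d}(M/S_1)=0\qquad\text{whenever }2g-3d>b.
$$
This property passes to extensions, sums, products and retracts. Shifting a
module by genus $h$ and degree $e$ changes its defect by $2h-3e$. A module whose
homology lies in $d\ge\max(0,g-n)$ has defect $\le2n$.

\begin{proposition}
\label{prop.defect}
The module $L(\Sym(\HH\ot U))$ has defect $\le6m+c$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Classes of genus two}

\begin{lemma}
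\label{lem.beta}
Every class in $H_1(\Ga_{2,1},F_2)$ of odd degree in $W$ is nilpotent modulo the
ideal of $H_\bullet(L)$ generated by $S_1$.
\end{lemma}

\begin{proof}
These classes have even parity, so they commute, and it suffices to treat a
spanning set. The element $-1\in\Sp(4,\Z)$ acts by $-1$ on
$F_2^{\mathrm{odd}}$, so the group in question is
$(H_1(\Tor_{2,1})\ot F_2^{\mathrm{odd}})_{\Sp(4,\Z)}$. The Torelli group
$\Tor_{2,1}$ is generated by separating twists and bounding pair maps \cite{Put}.
A separating twist commutes with a mapping class acting as $-1$ on $\HH$, so it
contributes nothing.

Up to a separating twist, a bounding pair map is the map $f$ which pushes one
handle around a curve in the other. The class of $f\ot(v_0\ot v)$ depends on the
coefficient $v_0$ of the moving handle only through its image in $S_1$. Now $S_1$
is spanned by the $G$-orbit of $\sigma$, and the ideal is stable under $G$. So it
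suffices to show that $\beta^2$ lies in the ideal when $\beta=f\ot(1\ot v)$.

Let $\Sigma=\Sigma_{2,1}$, trivialize its tangent bundle, and insert handles at
two points. This maps $\pi_1\Conf_2(\Sigma)$ to $\Tor_{4,1}$ and gives a map
$$
H_2(\Conf_2(\Sigma))\ot\Lambda(H_1(\Sigma)\ot W)\longrightarrow
H_2(\Ga_{4,1},F_4).
$$
Its image contains $\beta^2$. We show that the whole image lies in the ideal. The
Gysin sequence of the diagonal reads
$$
H_1(\Sigma)\to H_2(\Conf_2(\Sigma))\to H_1(\Sigma)^{\ot2}
\xrightarrow{\ \omega\ }\C .
$$
The image of $H_1(\Sigma)$, and lifts of the symmetric tensors, are spanned by
classes supported in annuli around nonseparating curves. Such a class misses a
handle of $\Sigma$, so its contribution is a sum of products with elements of
$S_1$.

For the alternating tensors, split $\Sigma$ along an arc into two pieces of genus
one. Enlarge them to pieces $\Sigma'$ and $\Sigma''$ meeting in a disc $D$. The
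generating loop $\gamma$ of $\Conf_2(D)$ bounds chains $z'$ in
$\Conf_2(\Sigma')$ and $z''$ in $\Conf_2(\Sigma'')$. The image of the cycle
$z'-z''$ in $H_1(\Sigma)^{\ot2}$ has alternating part a nonzero multiple of
$\omega'-\omega''$. As the splitting varies, these span the alternating tensors
killed by $\omega$.

The disc $D$ with the two inserted handles is a copy of $\Sigma_{2,1}$, and
$H_1(\Ga_{2,1},\C)=0$. So $\gamma$ bounds a chain $\rho$ in its mapping class
group. Let $v'$ and $v''$ be coefficients on $\Sigma'$ and $\Sigma''$. Then
$$
(z'-z'')\ot v'v''=\bigl((z'-\rho)\ot v'\bigr)\cdot v''
-v'\cdot\bigl((z''-\rho)\ot v''\bigr).
$$
Each term is the product of a cycle of genus three and an element of $S_1$.
\end{proof}

\subsection{Tensor powers}

\begin{lemma}
\label{lem.tensor}
The module $L(\HH^{\ot j})$ has defect $\le2j+c$.
\end{lemma}

\begin{proof}
The splitting complex of $\Sigma_{g,1}$ is $(g-3)$-connected \cite{GKRW}. This
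does not involve the coefficients. So, as in \cite{GKRW,GKRW2}, the
$E_2$-algebra $L$ has a minimal cell structure whose cells $(g,d)$ satisfy
$g\ge1$ and $d\ge g-1$. The skeletal filtration gives a spectral sequence which
starts from the free Gerstenhaber algebra on the cells. This is the free
supercommutative algebra on a basis of Lie words, and these also satisfy
$d\ge g-1$.

There are finitely many words with $2g-3d>0$, and they lie in bidegrees $(1,0)$
and $(2,1)$. The former may be taken to be the $s_i$, which have even degree in
$W$. A word of bidegree $(2,1)$ and even parity has odd degree in $W$. It is
therefore a cell with trivial attaching map, and represents a homology class.
Call these classes $\beta_1,\dots,\beta_n$.

The spectral sequence for $L/(S_1,\beta_1,\dots,\beta_n)$ starts from the tensor
product of a finite-dimensional exterior algebra and an algebra concentrated in
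$2g-3d\le0$. So $2g-3d$ is bounded above on the homology of this module.

A fixed power of each $s_i$ kills the homology of
$L/(S_1,\beta_1,\dots,\beta_l)$, for every $l$. By Lemma \ref{lem.beta}, so does
a fixed power of $\beta_{l+1}$. The long exact sequences now show, by descending
induction on $l$, that $2g-3d$ is bounded above on $H_\bullet(L/S_1)$. This is
the case $j=0$.

For general $j$, let $L'$ be the algebra obtained by replacing $W$ with
$W\oplus\C^j$, weighted by the degree in $\C^j$. Then $L$ is its weight zero
part, and $L(\HH^{\ot j})$ is a summand of its weight $j$ part. The skeletal
spectral sequence for $\C\ot_LL'$ starts from the free supercommutative algebra
on the Lie words of positive weight. A monomial of weight $j$ has at most $j$
factors, so it satisfies $d\ge g-j$. Hence $L(\HH^{\ot j})$ is built from free
$L$-modules on generators with $2g-3d\le2j$.
\end{proof}

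\subsection{Symmetric powers}

For a primitive class $x\in H_1(\Sigma_{g,1},\Z)$, let $\Ga(x)\subset\Ga_{g,1}$
and $\Sp(x)\subset\Sp(2g,\Z)$ be its stabilizers. The operation $\natural$ acts
on the groupoid of pairs $(\Sigma_{g,1},x)$, so
$$
L^x(V)=\bigoplus_{g\ge1}C_\bullet(\Ga(x),F_g\ot V(\HH_g))
$$
is an $L$-module. The maps $v\mapsto v\ot x^n$ define a map of modules
\begin{equation}
\label{eq.x}
L^x(V)\longrightarrow\prod_{n\ge0}L(V\ot\Sym^n\HH).
\end{equation}

\begin{lemma}
\label{lem.x}
The map \eqref{eq.x} is an isomorphism on $H_{g,d}$ for $d\le g-3$.
\end{lemma}

\begin{proof}
By \cite{Gai}, the representation $H_q(\Tor_{g,1},\C)$ is finite-dimensional and
algebraic for $q\le g-2$. Compare the Hochschild--Serre spectral sequences with
kernel $\Tor_{g,1}$, and dualize. It then suffices to show that
$$
\bigoplus_nH^p(\Sp(2g,\Z),\<\mu\>\ot\Sym^n\HH)\longrightarrow
H^p(\Sp(x),\<\mu\>)
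$$
is an isomorphism for all $\mu$ and all $p\le g-2$.

We use Borel's theorem in the range given in \cite{Tsh}: below degree $g$, the
cohomology of $\Sp(2g,\Z)$ is stable with trivial coefficients, and zero with
nontrivial irreducible coefficients. So the left side is the stable cohomology if
$\mu$ has at most one part, and is zero otherwise.

The group $\Sp(x)$ is an extension of $\Sp(2g-2,\Z)$ by a Heisenberg group $Q$. By
Kostant's theorem, the $\rho$-shifted highest weights of
$H^\bullet(Q,\<\mu\>)$ are obtained by deleting one entry from
$(\mu_1+g,\dots,\mu_g+1)$. The result can be $(g-1,\dots,1)$ only if $\mu=(n)$ and
the first entry is deleted. The trivial representation then occurs in degree $0$,
where it is spanned by $x^n$, and in degree $2g-1$. Borel's theorem for
$\Sp(2g-2,\Z)$ finishes the proof.
\end{proof}

Let $C_x$ be the complex of oriented curves on $\Sigma_{g,1}$ in the class $x$.
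Minahan \cite{Min} proved that the corresponding complex for $\Sigma_g$ is
$(g-3)$-acyclic, that is, its reduced homology vanishes up to degree $g-3$. The
same holds for $C_x$, since the fibres of the map which caps the boundary are
trees \cite{KLS}. We also need the following companion statement, for which we
include a proof; compare \cite{Min}.

\begin{lemma}
\label{lem.split}
The complex $Y_h$ of nonperipheral curves on $\Sigma_{h,2}$ which separate the two
boundary components is $(h-3)$-acyclic.
\end{lemma}

\begin{proof}
More generally, divide the boundary circles of a connected surface $\Sigma$ of
genus $h$ into nonempty sets $I$ and $J$. Let $Y(\Sigma)$ be the poset of
nonperipheral curves separating $I$ from $J$, ordered from $I$ to $J$. Put
$e=\min(|I|-1,1)$ and $e'=\min(|J|-1,1)$. We show by induction on
$-\chi(\Sigma)$ that $Y(\Sigma)$ is $(h-3+e+e')$-acyclic.

Choose two points on $I$, on different circles if $e=1$. The complex of
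nonseparating systems of arcs joining them is $(2h-2+e)$-connected \cite{Ha}. Let
$Z$ be the incidence complex of disjoint pairs, consisting of an arc system and a
chain in $Y(\Sigma)$.

Cutting along $p+1$ arcs leaves genus $h'\ge h-p-1+e$. We count the new circles
in $I$. If there are at least two circles in $I$, the curves disjoint from the
arcs form a poset which is $(h'-2+e')$-acyclic by induction. If there is one, the
poset has a minimum unless $h'=e'=0$, so the same bound holds. Projecting to the
arc complex shows that $Z$ is $(h-3+e+e')$-acyclic.

Now filter the cone of $Z\to Y(\Sigma)$ by the genus $h_1$ on the $I$ side of the
first curve of a chain. Each graded piece is a sum of tensor products of the
suspended arc complex of that side and the suspended poset of the other side. Its
homology lies in degrees at least $(2h_1+e)+(h-h_1-1+e')$. Hence
$H_i(Z)\to H_i(Y(\Sigma))$ is onto for $i\le h-2+e+e'$.
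\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.defect}]
Say that $V$ has type $(m,j)$ if it is a tensor product of $m$ symmetric powers of
$\HH$ and at most $j$ further copies of $\HH$. Let $b(m,j)$ be the supremum of the
defects of the modules $L(V)$ of this type. We claim that
\begin{equation}
\label{eq.rec}
b(m+1,j)\le\max\bigl(b(m,j+2)+2,\ 4\bigr).
\end{equation}
Together with Lemma \ref{lem.tensor}, this gives $b(m,j)\le6m+2j+c$, and the
proposition follows.

Let $V$ have type $(m,j)$, and form the $L$-module
$$
M=\bigoplus_{g\ge1}C_\bullet\bigl(\Ga(x),C_\bullet(C_x)\ot F_g\ot V(\HH_g)\bigr).
$$
The cones of $M\to L^x(V)$ and of \eqref{eq.x} have homology in $d\ge g-2$, so
they have defect $\le4$. Each $L(V\ot\Sym^n\HH)$ is a retract of the target of
\eqref{eq.x}. It therefore suffices to show that $M$ has defect $\le b(m,j+2)+2$.

Cut $\Sigma_{g,1}$ along a simplex of $C_x$, and call the piece containing the
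boundary the \emph{base}. Write its genus as $g-1-h$. The number $h$ does not
increase on passing to a face, and is unchanged by $\natural$. It defines a
filtration of $M$ by submodules, finite in each genus.

For $h\ge1$, a simplex consists of a pair of curves cutting off a copy of
$\Sigma_{h,2}$, together with a possibly empty simplex of $Y_h$. The group
$\Ga(x)$ is transitive on such pairs. The stabilizer is an extension
$$
1\to\Ga_{h,2}\to\operatorname{Stab}\to\Ga_{g-1-h,1}^2\to1,
$$
and the $h$th graded piece of $M$ is the complex of chains on the stabilizer with
coefficients in $\widetilde C_\bullet(Y_h)[2]\ot F_g\ot V(\HH_g)$. By Lemma
\ref{lem.split}, the first factor has homology in degrees $\ge h$. For $h=0$ the
same description holds with a single curve, with $\Ga_{0,2}=\Z$, and with $\C$ as
the first factor.

Filter the coefficients using $\C x\subset x^\perp\subset\HH_g$. The associated
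graded of $\HH_g$ is $\HH_{g-1-h}\oplus\HH_h\oplus\C^2$. So the graded
coefficients are sums of terms
$$
F_{g-1-h}\ot V'(\HH_{g-1-h})\ot V'',
$$
where $V'$ has type $(m,j)$ and $V''$ is a representation of $\Sp(\HH_h)$.

Next take chains on $\Ga_{h,2}$ and filter by homological degree. The group
$\Ga^2_{g-1-h,1}$ acts trivially on
$H_\bullet(\Ga_{h,2},\widetilde C_\bullet(Y_h)[2]\ot V'')$, because each of its
elements has a lift supported on the base. Since $\natural$ affects only the base,
all these filtrations are by $L$-modules. Thus $M$ is built from the modules
$$
\bigoplus_{g'}C_\bullet\bigl(\Ga^2_{g',1},F_{g'}\ot V'\bigr)\simeq
\bigoplus_{g'}C_\bullet\bigl(\Ga_{g',1},
C_\bullet(\Conf_2\Sigma_{g',1})\ot F_{g'}\ot V'\bigr),
$$
shifted by genus $h+1$ and by degree at least $h$.

Finally, the Gysin sequence makes $C_\bullet(\Conf_2\Sigma)$ an extension of
$C_\bullet(\Sigma\times\Sigma)$ by $C_\bullet(\Sigma)[1]$, naturally under
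$\natural$. So it is built from nonnegative shifts of $\C$, $\HH$ and
$\HH^{\ot2}$. The displayed modules therefore have defect $\le b(m,j+2)$. The
shift adds at most $2(h+1)-3h\le2$, which proves \eqref{eq.rec}.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}

\subsection{One boundary component}

\begin{proposition}
\label{prop.sections}
If $2g\ge3k+6m+c$, the natural map
$$
H_k(\Ga_{g,1},E_g)\longrightarrow H^0(X,\cB_k(g))
$$
is an isomorphism.
\end{proposition}

\begin{proof}
Let $M=L(\Sym(\HH\ot U))$, and let $\check M$ be its \v Cech complex, formed from
the localizations at products of the $s_i$. The fibre of $M\to\check M$ is a
colimit of shifts of the modules $M/(s_1^n,\dots,s_N^n)$. It is built from copies
of $M/S_1$, with the degree lowered by $N$ and the genus lowered by at least $N$.
By Proposition \ref{prop.defect},
$$
H_{g,k}(M)\cong H_{g,k}(\check M)\qquad\text{for }2g\ge3k+6m+c.
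$$
There is a spectral sequence
$H^p(X,\cB_q(g))\Rightarrow H_{g,q-p}(\check M)$, with $0\le p\le\dim X$. Only the
terms with $q\le k+\dim X+1$ affect degree $k$. After increasing $c$, Proposition
\ref{prop.vanishing} kills those with $p>0$.
\end{proof}

Let $\sA_{g,1}$ be the exterior algebra on $\cH^1(\Ga_{g,1})=\Lambda^3\HH$, modulo
the quadratic relations which hold in $\cH^2(\Ga_{g,1})$. The map
$\sA_{g,1}\to\cH^\bullet(\Ga_{g,1})$ is a stable isomorphism on each isotypic
component. We recall the reason; compare \cite[Section 4]{GG} and \cite{KRW}. By
(c), the quadratic relations include the IH relation. By invariant theory,
$(\sA_{g,1}\ot\HH^{\ot n})^{\Sp}$ is spanned by trivalent graphs with legs. Modulo
IH, a connected graph is determined up to sign by its genus and its legs. The
resulting spanning set maps to the basis (a).

Put
$$
B'_{k,g}=\bigl((\sA_{g,1}^k)^*\ot E_g\bigr)_{\Sp}.
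$$
The restriction maps $\sA_{g+1,1}\to\sA_{g,1}$ make $\bigoplus_{g\ge3}B'_{k,g}$ a
$G$-equivariant $S$-module, which receives a map from the part $g\ge3$ of $B_k$.
By the preceding paragraph, this map is an isomorphism after inverting $\sigma$.
By equivariance, the two modules define the same sheaf.

Multiplication by $\sigma$ is injective on $B'_{k,g}$. Indeed, its dual is
restriction of invariant tensors from genus $g+1$ to genus $g$, which is onto by
the first fundamental theorem of invariant theory. Thus the map of Proposition
\ref{prop.sections} factors as
$$
H_k(\Ga_{g,1},E_g)\longrightarrow B'_{k,g}\hookrightarrow H^0(X,\cB_k(g)).
$$
In our range the composite is an isomorphism, so the first map is one too. Take
the summand $\<\mu\>$ of $E_g$ and dualize. This proves Theorem \ref{thm.main}
with $\Ga_{g,1}$ and $\sA_{g,1}$ in place of $\Ga_g$ and $\sA_g$.

\subsection{Closed surfaces}
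\label{sub.closed}

We use the following results of \cite{Hain}. Let $\fu_g$, $\fu_g^1$ and
$\fu_{g,1}$ be the graded Lie algebras of the unipotent radicals of the relative
completions of $\Ga_g$, $\Ga_g^1$ and $\Ga_{g,1}$. They are generated in weight
one, and fit into exact sequences
$$
0\to\C\to\fu_{g,1}\to\fu_g^1\to0,\qquad
0\to\mathfrak p_g\to\fu_g^1\to\fu_g\to0.
$$
The first is the central extension given by the class $\psi$ of the marked point,
which has weight two. In the second, $\mathfrak p_g$ is the Lie algebra of
$\pi_1\Sigma_g$, and has the cohomology of $\Sigma_g$. In each case there is a
natural map $H^\bullet(\fu)\to\cH^\bullet(\Ga)$, bijective in degree one and
injective in degree two.

It follows that the part of $H^\bullet(\fu)$ where weight equals degree is the
quadratic algebra defined by $\cH^1(\Ga)$ and its relations in $\cH^2(\Ga)$. For
$\Ga_g$ and $\Ga_{g,1}$ this is $\sA_g$ and $\sA_{g,1}$. For $\Ga_g^1$, call it
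$\sA_g^1$. The first exact sequence gives $\sA_{g,1}=\sA_g^1/(\psi)$.

Work in the $\<\mu\>$-isotypic components, in the range already obtained. There
$\cH^\bullet(\Ga_g^1)\to\cH^\bullet(\Ga_{g,1})$ is onto. So the Gysin sequence
breaks into short exact sequences
$$
0\to\cH^{k-2}(\Ga_g^1)\xrightarrow{\ \psi\ }\cH^k(\Ga_g^1)\to\cH^k(\Ga_{g,1})\to0.
$$
Comparing with the right exact sequence for $\sA_g^1$, induction on $k$ shows that
$\sA_g^1\to\cH^\bullet(\Ga_g^1)$ is an isomorphism in this range.

Finally, let $\pi:\Ga_g^1\to\Ga_g$ be the projection. Integration over the fibre
is defined compatibly for the groups and the Lie algebras, and
$\pi_!(\psi\,\pi^*\alpha)=(2g-2)\alpha$. Hence $\varphi$ in degree $k$ is an
equivariant retract of $\sA_g^1\to\cH^\bullet(\Ga_g^1)$ in degree $k+2$. After a
last increase of $c$, this proves Theorem \ref{thm.main}. \qed

\section{The cohomology of the Torelli group}

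We now prove Theorem \ref{thm.torelli}. Let $\Omega$ be the de Rham complex of the
moduli space of curves with coefficients in $\cO(\Sp)$, so that
$H^\bullet(\Omega)=\cH^\bullet(\Ga_g)$. Below degree $g$, the cohomology of
$\Sp(2g,\Z)$ is the polynomial ring $P$ on the odd Chern characters of the Hodge
bundle. By Mumford's formula, these pull back to nonzero multiples of
$\kappa_1,\kappa_3,\dots$. Form the Koszul complex
$$
K=\Omega\ot^{\mathbb L}_P\C=\Omega\ot\Lambda[y_1,y_3,\dots].
$$

Filter the cochains of $\Ga_g$ by the cohomological degree of $\Tor_g$. By the
theorems of Gaifullin and Borel quoted in Lemma \ref{lem.x}, the $q$th graded
piece has cohomology $P\ot H^q(\Tor_g,\C)$ in total degrees $\le g-2$. Tensoring
down over $P$ gives
$$
H^k(K)\cong H^k(\Tor_g,\C)\qquad(k\le g-3),
$$
compatibly with restriction from $\cH^k(\Ga_g)$.

By \cite{Hain2}, $\Omega$ is modelled by a multiplicative mixed Hodge complex, and
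$\cH^1(\Ga_g)$ has weight one. The $\kappa_i$ are Hodge classes of weight $2i$.
Giving $y_i$ weight $2i$ makes $K$ a mixed Hodge complex. Filtering it by the
number of $y$'s gives a spectral sequence of mixed Hodge structures, starting from
$\cH^\bullet(\Ga_g)\ot\Lambda[y_1,y_3,\dots]$.

Apply Corollary \ref{cor.main} with $\eps/2$. Up to degree $k+1$, the
$\<\mu\>$-isotypic part of $\cH^\bullet(\Ga_g)$ is that of $\sA_g$, so its weight
equals its degree. An element of total degree $d$ containing $n$ of the $y_i$ then
has weight $d+n$. Differentials preserve weight and raise degree by one, so they
lower $n$ by exactly one. Thus only the Koszul differential is nonzero, which
proves (2).

The same degeneration shows that $\sA_g/(\kappa_1,\kappa_3,\dots)$ injects into
$H^\bullet(\Tor_g,\C)$ on these components. Every constituent of $\sA_g^k$ has
$|\mu|\le3k\le Cg$, and (1) follows. \qed

\section{Computations}
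\label{sec.compute}

The results above turn the stable character into the character in genus $g$. For
$\alpha\in\Z^r$, let $\chi(\alpha)$ be the virtual character of $G$ given by
Weyl's formula. It is zero, or an irreducible character up to sign. Write $\nu'$
for the partition conjugate to $\nu$.

\begin{proposition}
Let $\lambda$ have at most $m$ parts, and let $a_\nu$ be the stable dimension of
$H^k(\Ga_{g,1},\<\nu\>\ot\Schur^\lambda\HH)$. If $2g\ge3k+6m+c$, the character of
$G$ on $H_k(\Ga_{g,1},F_g\ot\Schur^\lambda\HH)$ is
$$
\sum_{\nu_1\le r}a_\nu\,\chi(g-\nu'_r,\dots,g-\nu'_1).
$$
The sum includes partitions $\nu$ with more than $g$ parts.
\end{proposition}

\begin{proof}
Stably,
$F_g=\Sym(\Sym^2W)\ot\bigoplus_\nu\<\nu\>\ot\Schur^{\nu'}W$ as a representation of
$\Sp(\HH)\times\GL(W)$. So the coefficient of $\Schur^\lambda U$ in $\cB_k$ has
$a_\nu$ composition factors $\Schur^{\nu'}\cS$. By Propositions
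\ref{prop.vanishing} and \ref{prop.sections}, the required character is the Euler
characteristic of its $g$th twist. Bott's theorem gives the formula.
\end{proof}

For $\lambda=\emptyset$, the stable numbers are given by \eqref{eq.gens}. In the
plethystic notation of \cite{GG},
$$
\sum_{k,\nu}a_\nu(k)\,t^ks_{\nu'}
=\Exp\Bigl(\sum_{2a+b\ge3}t^{2a+b-2}h_b\Bigr).
$$
Take $r=1$ and write $a_j$ for $a_{(1^j)}$. For $0\le j\le g$ and $2g\ge3k+c$, the
proposition becomes
$$
\dim H^k(\Ga_{g,1},\<1^j\>)=a_j(k)-a_{2g+2-j}(k).
$$

For example, let $g=3k-2n$ with $k$ large compared with $n$. Then $a_g(k)$ is the
coefficient of $q^n$ in $\prod_{i\ge1}(1-q^i)^{-\lfloor i/3\rfloor-2}$, and we
obtain the following table.

\begin{center}
\begin{tabular}{|l|ccccccc|}
\hline
$n$ & $0$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$\\ \hline
stable value $a_g(k)$ & $1$ & $2$ & $5$ & $11$ & $23$ & $44$ & $85$\\
$\dim H^k(\Ga_{g,1},\<1^g\>)$ & $1$ & $1$ & $3$ & $6$ & $12$ & $21$ & $41$\\
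\hline
\end{tabular}
\end{center}

The two rows differ from $g=3k-2$ on. So no stable range which is uniform in the
coefficients can have slope greater than $1/3$.

\end{document}
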